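\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\def\eps{\epsilon}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\be{\mathbf{e}}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}

\begin{document}
\title{Random walk of long period comets in the restricted three-body problem with crossing singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider comets on nearly parabolic orbits that cross the orbit of Jupiter, in the planar circular restricted three-body problem with small mass ratio $\mu$. The classical theory of these bodies (van Woerkom 1948, Oort 1950) assumes that the changes of energy at successive perihelia are independent random variables. We derive this description from Newton's equations, for Lebesgue typical initial phases. The rescaled energy converges to a Cauchy process, the probability of ejection tends to one, and we find the limit laws of the lifetime and of the final energy. For an open set of Jacobi constants this holds at all binding energies $\mu\ll\eps\le\mu^\beta$, for any $\beta>2/5$. For these constants and for each fixed small $\mu$ we also prove that the comets remaining forever in the zone $-c\mu^{2/5}<E$ without escaping have measure zero, and that the periodic ones are hyperbolic. The exponent $2/5$ is optimal. The proofs rely on the extraction of the crossing singularity (Mar\`o and Gronchi 2017), which here removes the critical points of the kick function.
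\end{abstract}

\section{Introduction}

A long period comet spends almost all its time far from the planets, and its energy changes only near perihelion. The change depends on the position of Jupiter at that moment. Since a tiny variation of the energy alters the period by many Jovian years, van Woerkom \cite{vW} and Oort \cite{Oort} treated the successive changes as independent random variables. Hammersley \cite{Ham} and Kendall \cite{Ken} developed the resulting probabilistic theory of the loss of comets.

Petrosky \cite{Pet} and Chirikov and Vecheslavov \cite{CV} replaced the equations of motion by a kicked twist map. The resonance overlap criterion then predicts a chaotic zone of binding energies up to the order $\mu^{2/5}$, where $\mu$ is the mass of Jupiter. Simulations of this map are found in \cite{MT}, and numerical evidence of L\'evy flights in \cite{ZSZ}. These arguments are not proofs, and the independence of the kicks has remained an assumption.

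The rigorous results on the restricted three-body problem concern special orbits. Horseshoes and oscillatory motions near the parabolic orbits are constructed in \cite{LS,GMS}, and in \cite{GLS} in the presence of close encounters with Jupiter. Gorodetski and Kaloshin \cite{GK} use homoclinic tangencies to obtain oscillatory sets of maximal Hausdorff dimension. Kolmogorov's conjecture that these sets have zero measure (see \cite{Ale}) is open. Stochastic limits have been obtained in \cite{CG,GKMR}, for suitably selected initial conditions near a normally hyperbolic invariant manifold. To our knowledge, no such limit was known for Lebesgue typical initial conditions.

The main obstacle is the same as for the standard map. A smooth periodic kick function has critical points, where hyperbolicity is lost and elliptic islands can form. We observe that an orbit crossing can remove this obstacle, because a periodic function with poles can be monotone.

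To study the poles we use the method of Mar\`o and Gronchi \cite{MG}, which continues \cite{GT}. The distance between the two bodies is replaced by the square root of its quadratic approximation, the resulting term is integrated explicitly, and the remainder is shown to be milder. In \cite{MG} this is applied to the resonant normal form of an asteroid, and gives a divergence at the phase that allows a collision. We apply it to a single passage of a comet.

We will prove that the energy of a comet launched with a random phase is approximated by a random walk with independent steps, for as long as it takes to eject the comet (Theorem~\ref{t:walk}). This holds for all the crossing Jacobi constants, with finitely many exceptions, at binding energies below some power of $\mu$. For comets with small perihelion distance we show that the kick function is monotone between its poles, and the result extends to every exponent larger than $2/5$. In this case we also obtain a statement for fixed $\mu$ and infinite time (Theorem~\ref{t:zone}). It contains Kolmogorov's conjecture for the oscillatory motions that eventually remain in the chaotic zone. In the probabilistic part we use densities on unstable curves, as in \cite{Dol} and, for a standard map with large parameter, in \cite{BDZ}, together with a variation estimate of Lasota--Yorke type \cite{LY}.

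Section~\ref{s:eq} contains the equations and the analysis of the motion far from the Sun. The singularities are treated in Section~\ref{s:sing}, and the map between successive aphelia in Section~\ref{s:map}. In Section~\ref{s:main} we state and prove the main results. The monotonicity of the kick function is established in the Appendix.

\section{The equations for the long period motion}\label{s:eq}

The Sun and Jupiter have masses $1-\mu$, $\mu$ and positions $-\mu\be$, $(1-\mu)\be$, where $\be=(\cos t,\sin t)$. The comet has position $q$, polar coordinates $(r,\varphi)$, radial velocity $p$ and angular momentum $G$. We set $\psi=t-\varphi$. The energy is
\[
E=\frac{p^2}2+\frac{G^2}{2r^2}-\frac1r-\mu U(r,\psi),\qquad
\mu U=\frac{1-\mu}{|q+\mu\be|}+\frac{\mu}{|q-(1-\mu)\be|}-\frac1r .
\]
We have $U=O(r^{-3})$ at infinity, and for $\mu=0$
\[
U=U_0=\frac1\Delta-\frac1r-\frac{\cos\psi}{r^2},\qquad \Delta=|q-\be|=\sqrt{1+r^2-2r\cos\psi}.
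\]
The Jacobi constant $H=E-G$ is conserved, and
\begin{equation}\label{Edot}
\dot E=-\mu\,\partial_\psi U .
\end{equation}
We fix $H$ with $0<|H|<\sqrt2$. The letters $c,C$ denote positive constants that depend only on $H$. An \emph{aphelion} is a local maximum of $r$ with $r>2$, and a solution \emph{escapes} if $r\to\infty$.

Consider the Keplerian orbit with small energy $x$ and angular momentum $x-H$, passing through perihelion at time $0$. Along it
\[
\psi=\theta+\pi+t-f(t),
\]
where $f$ is the signed true anomaly. We call $\theta\in\T=\mathbb R/2\pi\mathbb Z$ the \emph{phase}. The orbit crosses the circle $r=1$ transversally at two times $\pm t_c$. It hits Jupiter during this passage for two values $\pm\theta_c(x)$ of the phase.

We assume that $H$ is \emph{admissible}, meaning that $\theta_c(0)\ne-\theta_c(0)$ in $\T$. For $x=0$ the perihelion distance is $\varpi=H^2/2$, and
\[
t_c=\tfrac{\sqrt2}3(1+2\varpi)\sqrt{1-\varpi},\qquad |f(t_c)|=2\arccos\sqrt\varpi .
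\]
Both $t_c\pm|f(t_c)|$ are strictly monotone in $\varpi$. Therefore only finitely many values of $H$ are excluded, and none of them is close to $0$.

For large $r$, let $I(r,p)$ be the small energy of the Keplerian orbit through $(r,p)$ with Jacobi constant $H$. Then $E=I+\mu\Gamma$, where $\Gamma=O(r^{-3})$ is holomorphic in $(1/r,I,\psi,\mu)$. For $p\le0$ let $\tau$ be the increase of $\psi$ along this Keplerian orbit up to the next perihelion, and set $\theta=\psi+\tau+\pi$. For $p\ge0$ we use the previous perihelion, and set $\theta=\psi-\tau+\pi$. The reversing symmetry $(t,p,\psi)\mapsto(-t,-p,-\psi)$ exchanges the two cases and changes the sign of $\theta$.

We fix a large $\tau_0$ and call $\Sigma_\inn$, $\Sigma_\out$ the two sections $\tau=\tau_0$, with coordinates $(\theta,I)$. A distant aphelion is described by $x=I$ and by the phase $\theta$ of the \emph{next} passage. At such a point $\tau=T(x)/2$, with
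\[
T(x)=2\pi(-2x)^{-3/2}+2\pi\,\mathrm{sgn}\,H,\qquad T'(x)=\frac{6\pi}{2^{5/2}}\,|x|^{-5/2}>3|x|^{-5/2}.
\]

\begin{lemma}\label{l:far}
For small $\mu$ and small $x<0$, the solution leaving the aphelion $(\theta,x)$ reaches $\Sigma_\inn$ at the point given by
\begin{equation}\label{far}
I_\inn=x+\mu\,\alpha(\theta_\inn,x),\qquad \theta=\theta_\inn+\mu\,\sigma(\theta_\inn,x).
\end{equation}
For each small $x_0<0$ the functions $\alpha,\sigma,\partial_x\alpha$ are holomorphic and bounded by $C$ on the set $|\Im\theta_\inn|<c$, $|x-x_0|<c|x_0|^{5/2}$. On this set $\alpha=\alpha_0(\theta_\inn)+O(|x|+\mu)$, with $\alpha_0$ independent of $x$ and $\mu$.
\end{lemma}

\begin{proof}
With $\psi$ as independent variable, $(r,p)$ satisfy Hamilton's equations with Hamiltonian $I+\mu\Gamma$. Hence $dI/d\psi=\mu\Gamma_\tau$ and $d\tau/d\psi=-1-\mu\Gamma_I$, that is
\[
\frac{dI}{d\tau}=\mu\mathcal A,\quad \frac{d\theta}{d\tau}=\mu\mathcal B,\qquad
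\mathcal A=\frac{-\Gamma_\tau}{1+\mu\Gamma_I},\quad \mathcal B=\frac{\Gamma_I}{1+\mu\Gamma_I}.
\]
Rescale lengths by $\tau^{2/3}$ and times by $\tau$. The Keplerian arcs with $I\le0$ and $\tau_0\le\tau\le T(I)/2$ then form a compact family, rectilinear in the limit $\tau\to\infty$. So $r(\tau,I)$ extends holomorphically to the polydisc of radii $c\tau$, $c\tau^{-2/3}$, where $|r|\asymp\tau^{2/3}$ and $\Gamma=O(\tau^{-2})$. By Cauchy's estimates
\begin{equation}\label{symb}
\partial_I^j\partial_\theta^l\mathcal A=O(\tau^{-3+2j/3}),\qquad
\partial_I^j\partial_\theta^l\mathcal B=O(\tau^{-4/3+2j/3}).
\end{equation}
We prescribe $I$ at the aphelion and $\theta$ on the section:
\[
I(\tau)=x-\mu\int_\tau^{T(x)/2}\mathcal A,\qquad
\theta(\tau)=\theta_\inn+\mu\int_{\tau_0}^\tau\mathcal B .
\]
For complex $x$ as in the statement, the path of integration stays within distance $1$ of the real axis. By \eqref{symb} the right hand side is a contraction in the norm $\sup(\tau^{2/3}|\delta I|+|\delta\theta|)$. The fixed point is holomorphic in the data, and satisfies $I=x+O(\mu\tau^{-2})$, $\theta=\theta_\inn+O(\mu)$. This gives \eqref{far} and the bounds on $\alpha,\sigma$.

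The derivative of the fixed point with respect to $x$ solves a linear equation. By \eqref{symb} its integral operator has norm $O(\mu)$ with respect to $\sup(|\delta I|+\tau^{-2/3}|\delta\theta|)$. The inhomogeneous term is $(1+O(\mu T^{-3}T'),0)=(1+O(\mu),0)$. Thus $\partial_xI(\tau_0)=1+O(\mu)$, which bounds $\partial_x\alpha$.

Finally, let $\alpha_0=-\int_{\tau_0}^\infty\mathcal A\,d\tau$, computed at $I=\mu=0$ and $\theta=\theta_\inn$. The last claim follows from \eqref{symb}.
\end{proof}

Beyond the sections we have $\ddot r<0$ and $dI/dr=O(\mu r^{-4})$, as long as $I$ is small. Therefore a solution that leaves $\Sigma_\out$ at $(\theta_\out,I_\out)$, with $I_\out$ small, has two possible behaviors. It may escape, with limit energy $I_\out+O(\mu)$. Otherwise it reaches an aphelion $(\theta_1,x_1)$, and by symmetry
\begin{equation}\label{farout}
I_\out=x_1+\mu\,\alpha(-\theta_\out,x_1),\qquad
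\theta_1=\theta_\out-\mu\,\sigma(-\theta_\out,x_1)+T(x_1).
\end{equation}

\section{Extraction of the singularities}\label{s:sing}

For the parabola with phase $\theta$ we set
\[
V(\theta)=\int_{-\infty}^{\infty}U_0\,dt .
\]
This function is even, and it is analytic for $\theta\ne\pm\theta_c(0)$. For the Keplerian arc from $\Sigma_\inn$ to $\Sigma_\out$ with coordinates $(\theta,x)$ we define
\[
K_n(\theta,x)=-\int\partial_\psi U_0\,dt-\big[\Gamma|_{\mu=0}\big]_{\inn}^{\out},\qquad
K(\theta,x)=K_n(\theta,x)+\alpha_0(\theta)-\alpha_0(-\theta).
\]
Integrate \eqref{Edot} along the arcs of Lemma~\ref{l:far} and let $\mu,x\to0$. By dominated convergence, the terms containing $\alpha_0$ and $\Gamma$ are the two tails of the integral along the parabola. Hence
\[
K(\theta,0)=-V'(\theta).
\]
We denote by $d=d(\theta,x)$ the distance from $\theta$ to the set $\{\pm\theta_c(x)\}$.

\begin{lemma}\label{l:extr}
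Let $u(x)$ be the relative speed at the crossing and $\gamma(x)=2/u(x)$, so that $\gamma(0)=2/\sqrt{3+2H}$. Near each $\theta_*=\pm\theta_c(x)$ we have, uniformly for small $x$,
\[
K=\frac{\gamma(x)}{\theta-\theta_*}+O(|\log d|),\qquad
\partial_\theta K=-\frac{\gamma(x)}{(\theta-\theta_*)^2}+O(1/d).
\]
\end{lemma}

\begin{proof}
Only the integral of $1/\Delta$ over a short interval around the crossing time is singular. Take this time and $\theta_*$ as origins. Then
\[
q-\be=\mathbf u\,t-\mathbf v\,\theta+O(t^2+\theta^2),
\]
where $\mathbf u$ is the relative velocity and $\mathbf v$ is the velocity of Jupiter. These vectors are independent, because the crossing is transversal. Following \cite{MG} we introduce the approximated distance
\[
\Delta_*=|\mathbf ut-\mathbf v\theta|=\sqrt{d_*^2+u^2(t-t_*)^2},\qquad
d_*=\frac{|\mathbf u\times\mathbf v|}{u}\,|\theta|,\quad t_*=\frac{\mathbf u\cdot\mathbf v}{u^2}\,\theta .
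\]
The integral of $1/\Delta_*$ equals $-(2/u)\log|\theta|$ plus an analytic function. Since $\Delta^2-\Delta_*^2$ vanishes to third order and $\Delta_*\asymp|t|+|\theta|$, we have
\[
\Big|\partial_\theta^j\Big(\frac1\Delta-\frac1{\Delta_*}\Big)\Big|\le\frac{C}{(|t|+|\theta|)^{j}},\qquad j=1,2 .
\]
The integrals of these bounds are $O(|\log d|)$ and $O(1/d)$. Finally, $u(0)^2=2+1-2G$ with $G=-H$.
\end{proof}

We now compare the true passage with the Keplerian one.

\begin{lemma}\label{l:near}
Let $(\theta,I)\in\Sigma_\inn$ with $I$ small, and $d=d(\theta,I)$.
\begin{enumerate}
\item[i)] If $d\ge\mu^{2/3}/2$, the solution reaches $\Sigma_\out$, and
\[
I_\out=I+\mu K_n(\theta,I)+O(\mu^2|\log\mu|/d^2),\qquad \theta_\out=\theta+O(\mu/d),\qquad K_n=O(1/d).
\]
These functions and estimates extend to the complex polydisc of radius $cd$ around $(\theta,I)$.
\item[ii)] If $d\le2\mu^{2/3}$ and $|H|<1/2$, then at some time during the passage $E\le I-c\mu^{3/8}$.
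\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho(t)$ be the value of $\Delta$ on the real Keplerian arc. Near the crossing time that corresponds to the closer collision phase, taken as origin, we have $\varrho\asymp d+|t|$. Elsewhere $\varrho\ge c$, because $H$ is admissible. A complex change of the data of size $cd$ moves the arc by a small fraction of $\varrho$. So the complexified $\Delta$ has modulus comparable with $\varrho$, and $K_n=O(\int\varrho^{-2}dt)=O(1/d)$.

Let $z$ be the difference between the true and the Keplerian positions. Initially $z,\dot z=O(\mu)$. As long as $|z|\le c\varrho$ we have $|\ddot z|\le C|z|+C\mu\varrho^{-2}$, and integrating twice we find
\[
|\dot z|\le C\mu/d,\qquad |z|\le C\mu\,(|\log\mu|+\varrho/d).
\]
In case i) this gives $|z|\le C\varrho\,\mu^{1/3}|\log\mu|$, so the estimate holds on the whole arc. The implicit function theorem gives the intersection with $\Sigma_\out$ and the bound on $\theta_\out$. The error made by integrating \eqref{Edot} along the Keplerian arc is at most
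\[
C\mu\int\frac{|z|+\mu}{\varrho^3}\,dt+C\frac{\mu^2}d\le C\,\frac{\mu^2|\log\mu|}{d^2}.
\]

In case ii) we stop at the first time when $\varrho=\mu^{5/8}$. Up to this time $|z|\le C\mu|\log\mu|$. Moreover $d=o(\varrho)$, so that $q-\be=\mathbf ut+o(|t|)$ for small $t<0$. Since $\mathbf u\cdot\mathbf v=G-1$, equation \eqref{Edot} gives the change of energy
\[
-(1+o(1))\,\frac{\mu(1-G)}{u^2\,\mu^{5/8}}. \qedhere
\]
\end{proof}

By Lemma~\ref{l:extr}, $V''$ is positive near the collision phases. For small perihelion distances it is positive everywhere.

\begin{prop}\label{p:convex}
There is $H_0\in(0,1/2)$ such that, for $0<|H|\le H_0$, the value $H$ is admissible and $\inf V''>0$.
\end{prop}

The proof is given in the Appendix.

\section{The return map}\label{s:map}

We choose two parameters $\eps_*\le\mu^{2/5}$ and $\eta\in(0,1]$, and set
\[
L=\mu\,\eps_*^{-5/2},\qquad \delta=\frac1{\eta^2L}+\frac{\mu^{3/10}}\eta .
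\]
In this section $\mu$ and $\delta$ are smaller than a constant depending on $H$.

An aphelion $(\theta,x)$ with $-\eps_*<x<0$ is \emph{regular} if $d(\theta,x)\ge\mu^{2/3}$ and $|V''(\theta)|\ge\eta$. It \emph{survives} if it is regular and the next aphelion exists and has $x_1>-\eps_*$. At regular points
\begin{equation}\label{lower}
|\partial_\theta K(\theta,x)|\ge c\,\eta/d^2 .
\end{equation}
For small $d$ this follows from Lemma~\ref{l:extr}, and for the other values from $\partial_\theta K=-V''+O(\eps_*)$.

An \emph{unstable curve} is a graph $x(\theta)\in(-\eps_*,0)$ over a real interval, with $|x'|,|x''|\le|x|^{5/2}$. Over an interval of length $2\pi$ the value of $x$ varies by at most $2\pi\mu/L$. Along such a curve, a prime denotes the total derivative in $\theta$.

\begin{prop}\label{p:curve}
At a regular aphelion that is followed by another one,
\begin{equation}\label{incr}
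x_1=x+\mu K(\theta,x)+O(\mu^{13/10}/d).
\end{equation}
If the comet escapes instead, the same formula gives its limit energy, up to a further error $O(\mu)$.

On an unstable curve of length at most $2\pi$, the surviving points form at most $C$ intervals. The image of each of them is an unstable curve, and
\begin{equation}\label{expand}
|\theta_1'|\ge\frac1{C\delta},\qquad |\theta_1''|\le C\delta\,(\theta_1')^2 .
\end{equation}
\end{prop}

\begin{proof}
We combine Lemmas~\ref{l:far} and \ref{l:near} with Cauchy's estimates, using $\mu|\log\mu|/d\le\mu^{3/10}$. Along the curve, for $j=0,1,2$, we obtain
\[
I_\out=x+\mu\big[K_n(\theta,x)+\alpha_0(\theta)+\mathcal R\big],\qquad
|\mathcal R^{(j)}|\le\frac{C\mu^{3/10}}{d^{1+j}},\qquad
|(\theta_\out-\theta)^{(j)}|\le\frac{C\mu}{d^{1+j}}.
\]
In particular $|I_\out|\le C\mu^{1/3}$. The first assertions now follow from \eqref{farout}.

We differentiate the first equation in \eqref{farout}, and use $|x'|\le\mu/L$ and \eqref{lower}. This yields
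\begin{equation}\label{xprime}
x_1'=\mu\,\partial_\theta K+O\Big(\frac\mu L+\frac{\mu^{13/10}}{d^2}\Big)=\mu\,\partial_\theta K\,(1+O(\delta)).
\end{equation}
The regular points form at most $C$ intervals, because $V''$ is analytic between its poles. On each of them set $x_1=0$ where the comet escapes. The resulting function is continuous, since solutions close to an escaping one reach arbitrarily large distances. Where it is negative, it is strictly monotone in a fixed direction, by \eqref{xprime}. Hence $\{-\eps_*<x_1<0\}$ is an interval.

On this interval put $\Lambda=T'(x_1)x_1'$, where $T'$ is the derivative of $T$ with respect to its argument. Then $\mu T'\ge L$ and $|\Lambda|\ge c\eta\mu T'/d^2$. By Lemma~\ref{l:far}, a derivative in $x$ of $\sigma$ or of $\partial_x\alpha$ costs at most a factor $CT'$. Since $|\theta_\out'|\le C/d^2$, the second equation in \eqref{farout} gives
\[
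\theta_1'=\Lambda\,(1+O(\delta)).
\]
We differentiate both equations once more, using $(\theta_\out')^2+|\theta_\out''|\le C/d^3$ and $|T''|\le C|x_1|^{3/2}(T')^2$:
\[
|x_1''|\le \frac{C\mu}{d^3}+C\mu T'(x_1')^2,\qquad
|\theta_1''|\le C(|x_1|^{3/2}+\mu)\Lambda^2+\frac{C\mu T'}{d^3}.
\]
Moreover $\mu T'/d^3\le C\Lambda^2/(\eta^2L)$. This proves \eqref{expand}, and also $T'|x_1''|\le C\delta\Lambda^2$. Consequently
\[
\frac{dx_1}{d\theta_1}=\frac{1+O(\delta)}{T'(x_1)},\qquad
\Big|\frac{d^2x_1}{d\theta_1^2}\Big|\le\frac{C\delta}{T'(x_1)},
\]
so the image is an unstable curve.
\end{proof}

We now start from a circle $x=\mathrm{const}\in(-\eps_*,0)$ with the uniform probability measure, and we iterate. At each step we keep only the surviving points. We cut each image into arcs of length $2\pi$ and at most one shorter arc, and we call these arcs \emph{pieces}.

A piece carries a density $\rho(\theta)$, which we regard as a function on $\T$, extended by zero if the piece is short. Let $m$ be its integral and $v$ its total variation on $\T$, so that
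\begin{equation}\label{unif}
|\rho-m/2\pi|\le v .
\end{equation}
We write $m_k$, $v_k$ for the sums of $m$, $v$ over all the pieces after $k$ steps. Thus $m_0=1$, $v_0=0$, and $m_k$ is the probability of surviving $k$ times.

\begin{lemma}\label{l:var}
We have $v_{k+1}\le C\delta(m_k+v_k)$. In particular $v_k\le C\delta$ for all $k$.
\end{lemma}

\begin{proof}
The density on an image is $\rho/|\theta_1'|$. Sum its variations over the images of one piece, adding its values at their endpoints. By \eqref{expand} and \eqref{unif} the result is at most
\[
C\delta\,v+\int\rho\,\frac{|\theta_1''|}{(\theta_1')^2}\,d\theta+C\delta\sup\rho\le C\delta(m+v).
\]
The variation on $\T$ of a new piece of length $2\pi$ is at most twice its interior variation. For a shorter one it is at most twice the sum of the interior variation and the value at the endpoint of the image. So the cutting costs at most a factor $2$.
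\end{proof}

\section{Long term evolution of the energy}\label{s:main}

Place the comet at an aphelion at distance $1/\eps$, with $\psi$ uniformly distributed. Let $\nu\le\infty$ be the number of its passages through perihelion. For $k<\nu$ let $E_k$ be its energy at the $k$-th aphelion, so that $E_0=-\eps(1+o(1))$. For $k\ge\nu$ let $E_k$ be its limit energy. On solutions for which these quantities are not defined we assign them arbitrarily. We set $N=\eps/\mu$.

\begin{theorem}\label{t:walk}
For each admissible $H$ there is $\beta<1$ with the following property. Let $\mu\to0$ and $N\to\infty$, with $\eps\le\mu^\beta$. Then on an enlarged probability space there are independent uniform phases $\Theta_0,\Theta_1,\dots$ such that, for every $t_0>0$,
\begin{equation}\label{coupling}
\frac1\eps\ \max_{k\le\min(\nu,\,t_0N)}\Big|E_k-E_0+\mu\sum_{j<k}V'(\Theta_j)\Big|\longrightarrow0\quad\text{in probability}.
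\end{equation}
If $0<|H|\le H_0$, every $\beta\in(2/5,1)$ has this property.
\end{theorem}

For $b>0$ let $\mathcal Z(b)$ be the set of initial conditions with Jacobi constant $H$ whose solution has infinitely many aphelia for $t>0$ and satisfies $E(t)>-b\mu^{2/5}$ for all large $t$.

\begin{theorem}\label{t:zone}
Let $0<|H|\le H_0$. There are $b_1,b_2>0$ such that, for every sufficiently small $\mu$,
\begin{enumerate}
\item[i)] $\mathcal Z(b_1)$ has zero Liouville measure in the level of $H$;
\item[ii)] every orbit in $\mathcal Z(b_1)$ that is periodic in the rotating frame is hyperbolic;
\item[iii)] $\mathcal Z(b_2)$ contains an elliptic periodic orbit.
\end{enumerate}
\end{theorem}

We first draw two consequences. Let $X$ be the symmetric Cauchy process with
\[
X_0=-1,\qquad \E\,e^{i\lambda(X_t-X_0)}=\exp\Big(-\frac{2t|\lambda|}{\sqrt{3+2H}}\Big),
\]
and let $\zeta$ be its first passage time above $0$.

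\begin{cor}\label{c:cauchy}
Under the assumptions of Theorem~\ref{t:walk}, the process $E_{\lfloor Nt\rfloor}/\eps$ converges in law, in the Skorokhod topology, to $X_{\min(t,\zeta)}$. The probability that the comet escapes tends to $1$, and $\nu/N$ converges in law to $\zeta$. For $y>0$,
\[
\mathbb P(E_\nu\le y\eps)\longrightarrow\frac2\pi\arctan\sqrt y .
\]
\end{cor}

\begin{proof}
The variable $V'(\Theta_0)$ is symmetric. By Lemma~\ref{l:extr},
\[
\mathbb P(|V'(\Theta_0)|>y)\sim\frac{2\gamma(0)}{\pi y}\qquad(y\to\infty).
\]
Hence its characteristic function is $1-\gamma(0)|\lambda|+o(\lambda)$. For sums of independent, identically distributed variables, convergence to a stable law implies convergence of the rescaled paths to the stable process \cite{Sko}. So the walk in \eqref{coupling} converges to $X$.

It is classical (see \cite{Ray}) that $\zeta<\infty$ and $\sup_{t<\zeta}X_t<0<X_\zeta$ almost surely, and that $X_\zeta$ has density $1/(\pi\sqrt y\,(1+y))$. On the other hand, $E_k<0$ for $k<\nu$ and $E_\nu\ge0$. Therefore \eqref{coupling} shows that, with probability tending to $1$, $\nu$ is the first passage time of the walk above $0$. All the assertions follow.
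\end{proof}

A solution is \emph{oscillatory} if $\liminf r<\limsup r=\infty$ for $t\to+\infty$. Such a solution has infinitely many aphelia, and Theorem~\ref{t:zone} gives the following.

\begin{cor}
For $0<|H|\le H_0$ and small $\mu$, the oscillatory motions with $\liminf_{t\to+\infty}E(t)>-b_1\mu^{2/5}$ have measure zero.
\end{cor}

\subsection{Proof of Theorem~\ref{t:walk}}

\emph{Choice of the parameters.} If $0<|H|\le H_0$ we take $\eta=\min(1,\inf V'')$ and $\eps_*=\mu^{\beta'}$, with $2/5<\beta'<\beta$.

In general, let $\kappa\ge1$ be a bound for the multiplicities of the zeros of $V''$, which are finitely many. We take
\[
\eta=\mu^{1/4},\qquad \eps_*=\mu^{4/5},\qquad \beta=1-\frac1{6\kappa}.
\]
The set $\{|V''|<\eta\}$ then has measure $O(\mu^{1/(4\kappa)})$.

In both cases $\delta$ is bounded by a positive power of $\mu$, and $\eps_*/\eps\to\infty$. Moreover, the irregular phases on a piece have measure $o(1/N)$; for those with $d<\mu^{2/3}$ we use $N\le\mu^{-3/5}$. By \eqref{unif} and Lemma~\ref{l:var}, the probability that the iteration stops at an irregular aphelion within $t_0N$ steps tends to $0$.

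\medskip
\emph{The increments.} The initial phase is uniform on a circle $x=\mathrm{const}$. Let $\mathcal F_k$ be the $\sigma$-algebra on this circle generated by the preimages of the pieces at step $k$, and by all the Borel subsets of the set already discarded. These $\sigma$-algebras increase with $k$.

On each piece we fix one value $\bar x_k$ of $x$, so that $x_k=\bar x_k+O(\mu/L)$. We also choose a diffeomorphism $h$ of $\T$, at $C^1$ distance $O(\eps_*)$ from the identity, that translates fixed-size neighborhoods of $\pm\theta_c(\bar x_k)$ onto neighborhoods of $\pm\theta_c(0)$. By Lemma~\ref{l:extr},
\[
K(\theta,\bar x_k)=-V'(h(\theta))+O(\eps_*/d)+R,\qquad R=O(1+|\log d|).
\]
As a function of $h(\theta)$, the remainder $R$ tends to $0$ pointwise when $\bar x_k\to0$. Hence it tends to $0$ in $L^1$.

On the points still present at step $k$ we define an $\mathcal F_{k+1}$-measurable variable $\xi_k$ as follows:
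\begin{itemize}
\item $\xi_k=(\bar x_{k+1}-\bar x_k)/\mu$ if the point survives;
\item $\xi_k=(E_{k+1}-\bar x_k)/\mu$ if it is regular and does not survive;
\item $\xi_k=-V'(h(\theta_k))$ if it is irregular.
\end{itemize}
Write $\xi_k=-V'(h(\theta_k))+e_k$. By \eqref{incr}, at regular points
\[
|e_k|\le C\big(\mu^{3/10}/d+1/L\big)+|R|,
\]
with an additional $O(1)$ at the last step. The densities of the pieces have suprema with bounded sum, and $\int_{d\ge\mu^{2/3}}d^{-1}d\theta\le C|\log\mu|$. The last step occurs only once. Therefore
\begin{equation}\label{errors}
\sum_{k<t_0N}\E|e_k|=o(N).
\end{equation}

\medskip
\emph{The coupling.} Conditionally on a piece, the density of $h(\theta_k)$ differs from $1/2\pi$ by at most $C(v/m+\eps_*)$. Couple $h(\theta_k)$ maximally with a uniform variable $\Theta$. On the event where they differ, both variables have densities bounded by $C(v/m+\eps_*)$. Since $\int\min(|V'|,N)\,d\theta\le C\log N$, this coupling satisfies
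\begin{equation}\label{couple}
\E\min\big(|V'(h(\theta_k))-V'(\Theta)|,N\big)\le C(v/m+\eps_*)\log N .
\end{equation}

Let $\omega_0,\omega_1,\dots$ be independent auxiliary random numbers. Using $\omega_k$, draw $\Theta_k$ from the conditional law of $\Theta$ given $\mathcal F_{k+1}$ in this coupling. On the set already discarded, draw it uniformly and put $\xi_k=-V'(\Theta_k)$.

Given $\mathcal F_k$ and $\omega_0,\dots,\omega_{k-1}$, the variable $\Theta_k$ is uniform, while the previous ones are determined. So the $\Theta_k$ are independent. Since $\xi_k$ is $\mathcal F_{k+1}$-measurable, the pair $(\xi_k,\Theta_k)$ has the same conditional law as $(\xi_k,\Theta)$.

We sum \eqref{couple} over the pieces with weights $m$, and use Lemma~\ref{l:var} and \eqref{errors}:
\[
\sum_{k<t_0N}\E\min\big(|\xi_k+V'(\Theta_k)|,N\big)\le o(N)+Ct_0N(\delta+\eps_*)\log N=o(N).
\]
It follows that $\sum_{k<t_0N}|\xi_k+V'(\Theta_k)|=o(N)$ in probability.

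The sums of the $\xi_k$ telescope, and $E=x+O(\mu)$ at aphelia. This proves \eqref{coupling} up to and including the step at which the point is discarded, except on an event of vanishing probability.

It remains to exclude that the point is discarded because $x_{k+1}\le-\eps_*$. In that case the independent walk would reach $-\eps_*/2$ within $t_0N$ steps. Its maximal displacement is $O(\eps)$ in probability, by its convergence to $X$, so this event has vanishing probability too. Thus, with probability tending to $1$, the iteration stops before step $t_0N$ only if the comet escapes. \qed

\subsection{Proof of Theorem~\ref{t:zone}}

We take $\eta=\min(1,\inf V'')$ and $\eps_*=2b_1\mu^{2/5}$. Then $L=(2b_1)^{-5/2}$, so that $\delta$ is as small as we wish if $b_1$ and $\mu$ are small.

Consider a solution in $\mathcal Z(b_1)$. At an aphelion $\ddot r\le0$, which gives $E\le-c/r$. So all its late aphelia are distant and have $-\eps_*<x<0$. They also have $d\ge\mu^{2/3}$, by Lemma~\ref{l:near}\,ii), because $\mu^{3/8}\gg\mu^{2/5}$. Hence, from some time on, all its aphelia survive.

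i) Put $w=\mu^{2/3}$. For each piece there is an interval of phases of length $w$ on which no point of the piece is regular. By \eqref{unif},
\[
m_{k+1}\le m_k-w\Big(\frac{m_k}{2\pi}-v_k\Big).
\]
Together with Lemma~\ref{l:var}, for small $\delta$ this gives
\[
m_{k+1}+2wv_{k+1}\le\Big(1-\frac w{4\pi}\Big)(m_k+2wv_k).
\]
Thus $m_k\to0$ on each circle $x=\mathrm{const}$. By Fubini's theorem, the aphelia that survive forever have zero area. The union of their orbits has zero volume and contains $\mathcal Z(b_1)$.

ii) Take a short segment $x=\mathrm{const}$ through an aphelion of the periodic orbit. By \eqref{expand} its tangent vector grows exponentially under the return map. The derivative of the map over one period has determinant $1$, so it is hyperbolic.

iii) Let $\lambda=2/V''(\pi)$. We can choose $x_0\asymp-\mu^{2/5}$ with $T(x_0)\in2\pi\mathbb Z$ and $\mu T'(x_0)\to\lambda$. Set $x=x_0+\mu y$. By Lemmas~\ref{l:far} and \ref{l:near}, near $(\theta,y)=(\pi,0)$ the return map converges in $C^1$ to
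\[
y_1=y-V'(\theta),\qquad \theta_1=\theta+\lambda y_1 .
\]
Since $V$ is even, $(\pi,0)$ is a fixed point of this map. The trace of the derivative there is $2-\lambda V''(\pi)=0$. The fixed point therefore persists for small $\mu$, and it is elliptic. Along the corresponding orbit $E=x_0+O(\mu)$. \qed

\section{Conclusions}

We have justified the random walk model of long period comets in the planar circular restricted problem, for orbits crossing that of Jupiter. The crossing singularity has two effects. It produces the heavy tails of the kicks, so that the limit is a Cauchy process, with a scale fixed by the relative speed at the crossing. For small perihelion distances it also makes the kick function monotone. The return map is then uniformly expanding along unstable curves in a zone of binding energies of order $\mu^{2/5}$, and this order cannot be improved.

Our results do not cover the oscillatory motions that visit larger binding energies infinitely often, so Kolmogorov's conjecture in its full form remains open. We have not determined the largest set of Jacobi constants for which $V''>0$. The spatial problem, where crossings are exceptional, requires a different analysis.

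\appendix
\section{Appendix}

We prove Proposition~\ref{p:convex}. The proof ends with some finite sums of elementary terms, which can be checked with a pocket calculator.

\medskip
\emph{The rectilinear limit.} With $F=1/\Delta$ we have
\[
V''=\int F_{\psi\psi}\,dt+\int\frac{\cos\psi}{r^2}\,dt .
\]
As $H\to0$ the parabola tends to the rectilinear orbit $r=(9t^2/2)^{1/3}$, $\psi=\theta+t$, whose collision phases are $\pm\sqrt2/3$. The first integrand is bounded near the Sun and is $O(|t|^{-4/3})$ at infinity.

The second integral equals $-\int\ddot q\cdot\be\,dt=\int\dot q\cdot\dot\be\,dt$. Here $|\dot q|\le C|t|^{-1/3}$ and $|\ddot q|\le C|t|^{-4/3}$, uniformly in $H$. So this integral converges to $-A\cos\theta$, where
\[
A=2\int_0^\infty\dot r\sin t\,dt=\frac2{\sqrt3}\Big(\frac92\Big)^{1/3}\Gamma\Big(\frac23\Big)\in(2.581,\,2.582)
\]
and $\Gamma$ now denotes Euler's function. Away from the collision phases, $V''$ therefore converges uniformly to
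\[
W(\theta)+W(-\theta)-A\cos\theta,\qquad W(\theta)=\int_0^\infty F_{\psi\psi}(r(t),t+\theta)\,dt .
\]
Near them the estimate of Lemma~\ref{l:extr} is uniform in $H$. It is thus enough to show that
\begin{equation}\label{goal}
W(\theta)+W(-\theta)>A\cos\theta\qquad\text{for } 0\le\theta\le\pi,\quad \theta\ne\sqrt2/3 .
\end{equation}

\medskip
\emph{An integration by parts.} Put
\[
\ell=\log r,\qquad y=\frac{dt}{d\ell}=\frac{r^{3/2}}{\sqrt2},\qquad s=\frac{y^2}{1+y^2},\qquad w=\frac{y}{1+y^2}.
\]
Then $s_\ell=3w^2$ and $w_\ell=\frac32w(1-2s)$. Moreover
\[
F_{\ell\ell}+F_{\psi\psi}=r^2F^3,\qquad F_\ell=-\tfrac12F-\tfrac12(r^2-1)F^3,\qquad F_\psi=-r\sin\psi\,F^3 .
\]
Along the orbit $d/dt=y^{-1}\partial_\ell+\partial_\psi$, and these relations give
\begin{equation}\label{identity}
F_{\psi\psi}=\frac{P+Q\sin\psi}{\Delta^3}-\frac S\Delta+\frac d{dt}\Big(sF_\psi-wF_\ell-\frac34wF\Big),
\end{equation}
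where
\[
P=\frac{18-2r^2-3r^3+11r^5}{4(2+r^3)^2},\qquad
Q=\frac{3(6-r^3)\,r^{5/2}}{2\sqrt2\,(2+r^3)^2},\qquad
S=\frac{3r^3}{2(2+r^3)^2}.
\]
The boundary terms vanish, so $W$ is the integral of the first two terms of \eqref{identity}.

For $r\ge3$ we have
\[
\Delta\ge r-1,\qquad S\le\tfrac32r^{-3},\qquad |Q|\le\tfrac3{2\sqrt2}r^{-1/2},\qquad dt=\sqrt{r/2}\,dr .
\]
Also $P\ge|Q|$ for $3\le r\le6$, since there $4(2+r^3)^2|Q|\le10.4\,r^5$ and $3r^3+2r^2\le0.6\,r^5$. So the contribution of $r\ge3$ to $W$ is at least
\[
-\frac9{4\sqrt2}\int_3^\infty r^{-7/2}dr-\frac34\int_6^\infty\frac{dr}{(r-1)^3}>-0.056 .
\]

\medskip
\emph{The range $r\le3$.} We use the cells $[r_{j-1},r_j]$, with $r_j=j/4$ for $0\le j\le9$ and $r_{10}=3$. The corresponding times are $t_j=\frac{\sqrt2}3r_j^{3/2}$.

On $(0,3)$ the function $S$ has a single turning point, at $r^3=2$, and so does $Q$, at $r^3=32-\sqrt{964}$. The derivative of $P$ has the sign of $-8-126r+118r^3+9r^4-11r^6$. Hence $P$ has two turning points, a minimum near $1.08$ and a maximum near $2.15$. Evaluating at the endpoints and at the turning points, we find that on the $j$-th cell $P\ge P_j$, $Q_j^-\le Q\le Q_j^+$ and $S\le S_j$, with the values in Table~\ref{tab1}.

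\begin{table}[h]\centering\small
\begin{tabular}{c|cccccccccc}
$j$&1&2&3&4&5&6&7&8&9&10\\\hline
$P_j$&1.09&.96&.77&.66&.65&.68&.75&.81&.84&.77\\
$Q_j^-$&0&.04&.24&.49&.47&.26&.05&$-.12$&$-.25$&$-.42$\\
$Q_j^+$&.05&.25&.50&.59&.59&.48&.27&.06&$-.12$&$-.24$\\
$S_j$&.006&.042&.108&.167&.188&.188&.176&.149&.120&.096\\
$n_j$&.0001&.0005&.0037&.0165&.0241&.0146&.0093&.0065&.0054&.0167
\end{tabular}
\caption{Bounds on the cells.}\label{tab1}
\end{table}

For $a,S>0$ define
\[
g(D;a,S)=\begin{cases}aD^{-3/2}-SD^{-1/2}&\text{if } D\le3a/S,\\[2pt] -\frac23S\sqrt{S/(3a)}&\text{if } D\ge3a/S.\end{cases}
\]
This function of $D$ is convex and non-increasing, and it is at most $aD^{-3/2}-SD^{-1/2}$ for all $D>0$. Suppose that on the $j$-th cell $P+Q\sin\psi\ge a>0$, and that the time average of $\Delta^2$ is at most $D$. By Jensen's inequality, the contribution of the cell to $W$ is at least
\begin{equation}\label{cell}
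(t_j-t_{j-1})\,g(D;a,S_j).
\end{equation}

First take $a=P_j-\max|Q_j^\pm|$ and $D=\infty$. Then the contribution is at least $-n_j$, with $n_j$ as in Table~\ref{tab1}, for every $\theta$. Therefore $W>-0.154$ everywhere. Since $A\cos1.7<-0.33$, this proves \eqref{goal} for $\theta\ge1.7$.

Now let $\theta$ vary in an interval $[\theta',\theta'']\subset[0,1.7]$, and let $\Psi$ be the range of $\psi=t\pm\theta$ on the $j$-th cell. In \eqref{cell} we take
\[
a=P_j+\min\{Q\sin\psi:\ Q_j^-\le Q\le Q_j^+,\ \psi\in\Psi\},
\]
and for $D$ the smaller of the two numbers
\[
\max_{r\in\{r_{j-1},r_j\},\ \psi\in\Psi}(1+r^2-2r\cos\psi),\qquad
\max_{\theta\in\{\theta',\theta''\}}\ \frac12\sum_{i=j-1}^{j}\big[(r_i-1)^2+r_j(t_i\pm\theta)^2\big].
\]
The second number is a valid bound because $\Delta^2\le(r-1)^2+r_j\psi^2$ on the cell, and the right hand side is convex in $t$ and in $\theta$.

Let $W^+$ be the sum of the terms \eqref{cell} over $j\le6$ for $\psi=t+\theta$, and $W^-$ their sum over $j\le9$ for $\psi=t-\theta$. The remaining cells and the two tails contribute at least
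\[
-(n_7+n_8+n_9)-2(n_{10}+0.056)>-0.17 .
\]
It suffices then to check that $W^++W^->A\cos\theta'+0.17$. Table~\ref{tab2} lists $W^\pm$, rounded down, and the right hand side, rounded up.

\begin{table}[h]\centering\small
\begin{tabular}{c|cccccccccc}
$\theta'$&0&.4&.8&1&1.1&1.175&1.25&1.325&1.4&1.5\\
$\theta''$&.4&.8&1&1.1&1.175&1.25&1.325&1.4&1.5&1.7\\\hline
$W^+\ge$&.80&.44&.35&.31&.28&.25&.23&.21&.18&.14\\
$W^-\ge$&2.90&3.80&2.05&1.54&1.23&.99&.81&.66&.51&.29\\
$A\cos\theta'+.17\le$&2.76&2.55&1.97&1.57&1.35&1.17&.99&.80&.61&.36
\end{tabular}
\caption{Verification of \eqref{goal} for $\theta\le1.7$.}\label{tab2}
\end{table}

For example, on $[1.25,1.325]$ the nine terms of $W^-$ are, to three decimals,
\[
.061,\quad .079,\quad .031,\quad .001,\quad .017,\quad .104,\quad .229,\quad .213,\quad .089 .
\]
The required inequality holds in every column. This proves \eqref{goal}, and with it Proposition~\ref{p:convex}. \qed

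\end{document}
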